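\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand\A{\mathcal A}
\newcommand\cO{\mathcal O}
\newcommand\yd{\mathcal{YD}}
\newcommand\g{\mathfrak g}
\newcommand\fa{\mathfrak a}
\newcommand\m{\mathfrak m}
\newcommand\n{\mathfrak n}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\id}{id}
\numberwithin{equation}{section}

\title{Uniqueness of quantum groups in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
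We classify the deformations of the tensor category of representations of a connected reductive group over an algebraically closed field of characteristic $p$, for all odd $p$, with $p\neq3$ in the presence of a factor of type $G_2$. They are exactly the $3$-cocycle twists of Lusztig's quantum group, regarded as a family in the parameter $q+q^{-1}$. For a simple group, the universal deformation ring is $W[[t]][\tau]/(\tau^m-1)$, where $W$ is the ring of Witt vectors and $m$ is the $p$-part of the order of the scheme-theoretic center. This extends Drinfeld's uniqueness theorem to positive and mixed characteristic, with no bound on $p$ in terms of the rank. Neither restriction on $p$ can be removed.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the deformation theory of the tensor category $\Rep(G)$, where $G$ is a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$. Lusztig's integral form of the quantum group deforms this category, in equal as well as in mixed characteristic. We address the following question.

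\begin{question}\label{ques}
Does every deformation of $\Rep(G)$ come from the quantum group? In particular, what are the lifts of $\Rep(G)$ to characteristic zero?
\end{question}

Following Drinfeld, a deformation of $\Rep(G)$ means here a flat deformation of the coordinate algebra $\cO(G)$ as a coquasi-bialgebra, taken up to twisting.

In characteristic zero, the uniqueness of the deformation goes back to Drinfeld \cite{dr}; see also \cite{ss} and \cite[Section 7]{eno}. The category is then semisimple, so that only its associativity constraint can move, and the relevant cohomology is $(\Lambda^*\g)^G$, where $\g={\rm Lie}(G)$ (compare Parshall-Wang \cite{pw}). Away from the formal setting, the quantum group can also be twisted by a $3$-cocycle on the dual of the center. Such twists occur in the Kazhdan-Wenzl classification in type $A$ \cite{kw}, and are studied for all types in \cite{ny}. In positive characteristic there are rigidity and lifting theorems for semisimple cosemisimple Hopf algebras \cite{eg} and for fusion categories of non-zero dimension \cite{eno}.

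All these results depend on semisimplicity, and we are not aware of an earlier answer to Question \ref{ques}. Two new features appear. First, the underlying abelian category does deform: over $k[[q-1]]$, the generic fibre of the quantum group has semisimple representations. Second, the cocycle twists can be infinitesimally close to the identity, and then the deformation problem is obstructed.

We answer Question \ref{ques} under the following assumption:
\begin{equation}\label{star}
p\neq2,\quad\text{and}\quad p\neq3\ \text{ if $G$ has a simple factor of type }G_2.\tag{$*$}
\end{equation}
Let $s$ be the number of simple factors of $G$, and let $\Gamma$ be the character group of its center. To a deformation over an artinian local ring $(R,\m)$ we attach a parameter $t\in\m^s$, read off from a $6j$-symbol. We prove (Theorem \ref{main}) that
\begin{itemize}
\item every $t\in\m^s$ occurs, and the quantum group has parameter $t_i=q_i+q_i^{-1}-2$;
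\item the deformations with a given parameter form a torsor under $H^3(\Gamma,1+\m)$.
\end{itemize}
Hence every deformation is a twisted quantum group after adjoining the $q_i$ to $R$. Note that \eqref{star} allows all odd primes dividing the order of the center, and the odd bad primes of $E_6,E_7,E_8,F_4$. We do not classify the deformations when \eqref{star} fails. We show instead that ${\rm PGL}_2$ in characteristic $2$ and $G_2$ in characteristic $3$ have additional first order deformations, so that the theorem is false for them.

The cohomology that controls the problem is that of Gerstenhaber-Schack \cite{gs}. We estimate it in low degrees, using its description as an $\Ext$ functor \cite{ta}, resolutions by free Yetter-Drinfeld modules \cite{bi1,bi2}, and good filtrations. The quantum group then shows that the estimate is sharp, and this in turn determines the obstructions that we need.

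Section 2 collects the preliminaries, and Section 3 contains the cohomology computation. The parameter of a deformation is constructed in Section 4. In Section 5 we descend the quantum group to the ring generated by the $q_i+q_i^{-1}$. The classification is proved in Section 6, and Section 7 deals with the two counterexamples.

\section{Preliminaries}

Here we set up the deformation problem and recall the complex that governs it.

\subsection{Notations and conventions}
Let $W$ be the ring of Witt vectors of $k$. Unless otherwise stated, $R$ is an artinian local $W$-algebra with maximal ideal $\m$ and residue field $k$. An ideal $I\subset\m$ is called small if $\m I=0$. Objects over a complete noetherian local ring are compatible systems of objects over its artinian quotients.

Let $\Gamma$ be the quotient of the character lattice of $G$ by the root lattice, so that the center $Z$ of $G$ has coordinate algebra $k\Gamma$. We write $G/Z=G_1\times\cdots\times G_s$, with $G_i$ simple and adjoint, and we put
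$$A=\cO(G),\qquad \g={\rm Lie}(G),\qquad \fa={\rm Lie}(G/Z).$$
The restriction map is denoted $\pi:A\to k\Gamma$. It defines an algebra grading $A=\bigoplus_{\gamma\in\Gamma}A_\gamma$ by non-zero subcoalgebras. Cochains on $\Gamma$ are always normalized.

For a dominant weight $\mu$, the Weyl, induced and simple modules are denoted $V(\mu)$, $\nabla(\mu)$ and $L(\mu)$. We use the following facts, see \cite[Part II]{ja}.
\begin{enumerate}
\item[(R1)] $\Ext^n_G(V(\mu),\nabla(\nu))$ is $k$ if $n=0$ and $\mu=\nu$, and is zero otherwise. The modules $V(\mu)$ and $\nabla(\mu)$ have no self-extensions in positive degrees.
\item[(R2)] Direct summands and tensor products of modules having a good filtration have a good filtration (Mathieu \cite{ma} for tensor products in general).
\end{enumerate}
By (R1), a finite-dimensional module $M$ with a good filtration has no higher cohomology, and $\dim M^G$ is the coefficient of the trivial Weyl character in the character of $M$. So this dimension can be computed in characteristic zero.

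\subsection{Deformations}
Fix a free $W$-module $A_W$ lifting $A$, with lifts of $1$ and $\varepsilon$ such that $\varepsilon(1)=1$, and put $A_R=R\otimes_WA_W$. A \emph{structure} over $R$ is a triple $\A=(\Delta,\cdot,\phi)$ consisting of an $R$-linear coproduct, product and trilinear form on $A_R$, which reduce modulo $\m$ to the coproduct of $A$, the product of $A$ and $\varepsilon^{\otimes3}$. We require that $1$ is a grouplike unit, that $\varepsilon$ is a multiplicative counit, and that $\phi$ agrees with $\varepsilon^{\otimes 3}$ when one argument is $1$.

\begin{definition}
A structure is a \emph{deformation} if it is a coquasi-bialgebra, that is, if
\begin{gather*}
(\Delta\otimes\id)\Delta=(\id\otimes\Delta)\Delta,\qquad \Delta(xy)=x_1y_1\otimes x_2y_2,\\
x_1(y_1z_1)\,\phi(x_2,y_2,z_2)=\phi(x_1,y_1,z_1)\,(x_2y_2)z_2,\\
\phi(x_1,y_1,z_1w_1)\phi(x_2y_2,z_2,w_2)=\phi(y_1,z_1,w_1)\phi(x_1,y_2z_2,w_2)\phi(x_2,y_3,z_3).
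\end{gather*}
\end{definition}

The comodules over a deformation that are finite free over $R$ form a monoidal category, with associativity constraint given by $\phi$. A \emph{gauge transformation} $(f,J)$ consists in twisting by a normalized bilinear form $J\equiv\varepsilon\otimes\varepsilon \pmod\m$, and then transporting the structure along an $R$-linear map $f\equiv\id\pmod\m$ that preserves $1$ and $\varepsilon$. It induces a monoidal equivalence between the comodule categories. Gauge transformations are the arrows of a groupoid, and we denote by $\Def_G(R)$ the set of gauge classes of deformations. Since $f$ and $J$ are subject to no further equation, a gauge transformation over a quotient of $R$ lifts to $R$ as soon as its source does.

Each linear form $u\equiv\varepsilon\pmod \m$ with $u(1)=1$ gives an \emph{inner} gauge automorphism $\iota(u)$ of a deformation: $J$ is the coboundary of $u$, and $f$ is conjugation by $u$. The inner automorphisms form a group.

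\subsection{The Gerstenhaber-Schack complex}
The normalized Gerstenhaber-Schack bicomplex \cite{gs} is
$$C^{a,b}=\Hom_k\big((A/k1)^{\otimes b},(\ker\varepsilon)^{\otimes a}\big),\qquad a,b\geq0,$$
with the Hochschild differential in $b$ and the Cartier differential in $a$. We write $D$ for its total differential and $H_{\rm GS}^*(A)$ for its cohomology. Let $C^n$ be the sum of the $C^{a,b}$ with $a+b=n$ and $b\geq1$. The omitted row computes $H^*(G,k)=k$, so $H^n(C)=H_{\rm GS}^n(A)$ for $n\geq2$.

Let $I$ be a small ideal. The structures congruent to $\A$ modulo $I$ are the $\A+c$ with $c\in C^3\otimes I$, the three components of $c$ being the changes in coproduct, product and associator. The gauge transformations congruent to the identity are the $1+b$ with $b\in C^2\otimes I$. With the appropriate signs in these identifications, expanding the axioms gives the following standard statement \cite{gs,ss}.

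\begin{lemma}\label{lin}
\begin{enumerate}
\item Suppose that $\A$ satisfies the first three axioms, and satisfies the last one up to an error $o\in C^{0,4}\otimes I$. Then $\A+c$ is a deformation if and only if $Dc=-o$.
\item If $\A$ is a deformation, then $1+b$ transforms $\A$ into $\A+Db$.
\item For $v\in C^1\otimes I$ we have $\iota(\varepsilon+v)=1+Dv$.
\end{enumerate}
\end{lemma}

In particular $\Def_G(k[\epsilon]/\epsilon^2)=H^3_{\rm GS}(A)$.

Let $\yd$ be the category of Yetter-Drinfeld modules over $A$. As $A$ is commutative, these are the $A$-modules that are equivariant for the conjugation action of $G$. The forgetful functor to $G$-modules has an exact left adjoint $V\mapsto V\boxtimes A$, whose values are the free Yetter-Drinfeld modules of \cite{bi1}. Before normalization, the bicomplex is $\Hom_\yd(P_\bullet,I^\bullet)$, where $P_\bullet$ is the bar resolution of $k$ by free Yetter-Drinfeld modules and $I^\bullet$ is the cobar resolution by co-free ones. This gives Taillefer's isomorphism
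$$H_{\rm GS}^*(A)\simeq\Ext^*_\yd(k,k),$$
see \cite{ta} and \cite[Section 5]{bi2}.

A $k\Gamma$-module is an object of $\yd$, through $\pi$ and the trivial action of $G$. This exact functor induces maps
$$\pi^*:H^n(\Gamma,k)\longrightarrow H^n_{\rm GS}(A).$$
Since $\pi$ induces a morphism from $P_\bullet$ to the bar resolution of $\Gamma$, these maps are given on cochains by $w\mapsto w\circ\pi^{\otimes n}\in C^{0,n}$.

\subsection{Twisting by cocycles on $\Gamma$}

\begin{lemma}
For any deformation $\A$, the grading of $A$ lifts uniquely to a decomposition $\A=\bigoplus_\gamma\A_\gamma$ into subcoalgebras. We have $1\in\A_0$ and $\A_\gamma\A_{\delta}\subset\A_{\gamma+\delta}$.
\end{lemma}

\begin{proof}
The grading of $A$ is given by central idempotents of $A^*$. The convolution algebra $E=\Hom_R(\A,R)$ satisfies $E/\m E=A^*$, so they lift to idempotents $e_\gamma$. The modules $e_\gamma E(1-e_\gamma)$ and $(1-e_\gamma)Ee_\gamma$ vanish modulo the nilpotent ideal $\m$, so they vanish. Hence the $e_\gamma$ are central, and therefore unique and orthogonal. The corresponding subcoalgebras span $\A$, since they do so modulo $\m$.

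The product is a coalgebra map, so $x\otimes y\mapsto e_{\gamma+\delta}(xy)$ is an idempotent of the dual algebra of $\A_\gamma\otimes\A_\delta$. It is congruent to the unit, hence equal to it. Likewise $e_0(1)=1$.
\end{proof}

By uniqueness, gauge transformations respect the gradings. For a $3$-cochain $\omega$ on $\Gamma$ with values in $1+\m$, let $\A^\omega$ be the structure obtained by multiplying $\phi$ by $\omega(\gamma,\gamma',\gamma'')$ on $\A_\gamma\otimes\A_{\gamma'}\otimes\A_{\gamma''}$. It satisfies the first three axioms, and the two sides of the last one differ by the factor $d\omega$. A $2$-cochain $\beta$, used as a twist $J$, is a gauge transformation $\A^\omega\to\A^{\omega\,d\beta}$. Thus $H^3(\Gamma,1+\m)$ acts on $\Def_G(R)$.

\section{Gerstenhaber-Schack cohomology in low degrees}

In this section we compare $H^*_{\rm GS}(A)$ with the cohomology of $\Gamma$. The first statement holds for any $p$. For $M=k$ it is a form of the relation with the cohomology of $G$ studied in \cite{gs,pw}.

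\begin{proposition}\label{ss}
For $M\in\yd$ finitely generated over $A$, there is a natural spectral sequence
$$E_2^{a,b}=H^a(G,\Ext^b_A(M,k))\Longrightarrow\Ext^{a+b}_\yd(M,k).$$
Moreover $\Ext_A^b(k,k)\simeq\Lambda^b\g$ and $\Ext^b_A(k\Gamma,k)\simeq\Lambda^b\fa$ as $G$-modules.
\end{proposition}

\begin{proof}
As $A$ is noetherian, $M$ has a resolution $F_\bullet$ by modules $V\boxtimes A$ with $V$ finite-dimensional. Let $K^\bullet$ be an injective resolution of $k$ in $\yd$. Its terms are injective $G$-modules, because the forgetful functor has an exact left adjoint. We have $\Hom_A(V\boxtimes A,-)=V^*\otimes-$. Hence $\Hom_A(F_\bullet,K^\bullet)$ is a complex of injective $G$-modules, quasi-isomorphic to $\Hom_A(F_\bullet,k)$. Its invariants compute $\Ext_\yd^*(M,k)$, and we take the hypercohomology spectral sequence.

The first isomorphism holds because $G$ is smooth. For the second, put $B=\cO(G/Z)$. Then $A$ is flat over $B$ and $k\Gamma=k\otimes_BA$, so $\Ext^b_A(k\Gamma,k)=\Ext^b_B(k,k)=\Lambda^b\fa$.
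\end{proof}

We assume \eqref{star} from now until the end of Section 6. The next lemma is well known.

\begin{lemma}\label{adj}
If $\theta$ is the highest root of $G_i$, then ${\rm Lie}(G_i)\simeq\nabla(\theta)$.
\end{lemma}

\begin{proof}
A non-zero submodule $N$ is an ideal and a sum of weight spaces. The roots generate the character lattice of $G_i$, so no non-zero element of weight zero commutes with all the root vectors. Hence $N$ contains a root vector, and so all those of the same length. The non-zero Chevalley structure constants are $\pm1,\pm2$, and also $\pm3$ in type $G_2$. They are invertible by \eqref{star}, so $N$ contains the root vectors of both lengths. In particular $e_\theta\in N$.

By Frobenius reciprocity there is a map ${\rm Lie}(G_i)\to\nabla(\theta)$ which is non-zero on $e_\theta$. It is therefore injective, and the dimensions agree.
\end{proof}

\begin{theorem}\label{cohom}
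The map $\pi^*:H^2(\Gamma,k)\to H^2_{\rm GS}(A)$ is bijective, and there is an exact sequence
$$0\to H^3(\Gamma,k)\overset{\pi^*}\longrightarrow H^3_{\rm GS}(A)\longrightarrow E\longrightarrow H^4(\Gamma,k)\overset{\pi^*}\longrightarrow H^4_{\rm GS}(A)$$
with $\dim E\leq s$.
\end{theorem}

\begin{proof}
Since $p$ is odd, $\Lambda^2\fa$ is a direct summand of $\fa\otimes\fa$. By Lemma \ref{adj} and (R2), the modules $\fa$, $\Lambda^2\fa$ and $\Lambda^2\fa\otimes\fa$ have good filtrations. Their spaces of invariants thus have the same dimensions as in characteristic zero, namely $0$, $0$ and $s$. For the last one, recall that a complex simple Lie algebra occurs exactly once in its exterior square \cite{ko}. The comultiplication $\Lambda^3\fa\to\Lambda^2\fa\otimes\fa$ is injective in any characteristic, so $\dim(\Lambda^3\fa)^G\leq s$.

Consider Proposition \ref{ss} for $M=k\Gamma$. By the above, the rows $b\leq2$ vanish, except for $E_2^{0,0}=k$. Hence
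\begin{equation}\label{low}
\Hom_\yd(k\Gamma,k)=k,\quad\Ext^1_\yd(k\Gamma,k)=\Ext^2_\yd(k\Gamma,k)=0,\quad\dim\Ext^3_\yd(k\Gamma,k)\leq s.
\end{equation}
The exact functor from $k\Gamma$-modules to $\yd$ has right adjoint $\Hom_\yd(k\Gamma,-)$, which therefore preserves injectives. We get a Grothendieck spectral sequence
$$H^a(\Gamma,\Ext^b_\yd(k\Gamma,k))\Longrightarrow\Ext^{a+b}_\yd(k,k)$$
whose edge map is $\pi^*$. By \eqref{low}, its rows $b=1,2$ vanish. The result follows, with $E=\Ext^3_\yd(k\Gamma,k)^\Gamma$.
\end{proof}

\section{The parameter of a deformation}

We now attach $s$ scalars to a deformation $\A$ over $R$. A \emph{lift} of a finite-dimensional $G$-module $M$ is an $\A$-comodule $\widetilde M$, free over $R$, with reduction $M$.

\begin{lemma}\label{lift}
\begin{enumerate}
\item If $\Ext^1_G(M,N)=0$, then for any lifts the module $\Hom^\A(\widetilde M,\widetilde N)$ is free, and its formation commutes with base change.
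\item The modules $V(\mu)$ and $\nabla(\mu)$ have lifts, unique up to isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The module in (1) is $H^0$ of the cobar complex $K^n=\Hom_R(\widetilde M,\widetilde N\otimes\A^{\otimes n})$. This is a complex of free $R$-modules whose reduction computes $\Ext_G^*(M,N)$. Recall that a map of free $R$-modules which is injective modulo $\m$ is split injective. Write $K^0=H\oplus K'$, where $H$ lifts $\Hom_G(M,N)$. Then $d:K'\to K^1$ is split injective, and so is $K^1/dK'\to K^2$ by the hypothesis. Thus $dK^0=dK'$, and the kernel of $d$ on $K^0$ projects isomorphically onto $H$. The same holds after any base change.

In (2), uniqueness follows from (1) and (R1). The obstruction to lifting a coaction across a small ideal $I$ is the class of its coassociativity defect in $\Ext_G^2(M,M)\otimes I$, which vanishes by (R1).
\end{proof}

For each $i$, fix a short simple root $\alpha$ of $G_i$ (all roots are short in the simply laced case). Let $\lambda$ be the sum of the positive roots of $G$, so that $\langle\lambda,\alpha^\vee\rangle=2$, and put
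$$M=V(\lambda),\qquad\mu=2\lambda-\alpha,\qquad\nu=3\lambda-\alpha.$$
These weights are dominant and lie in the root lattice.

\begin{lemma}\label{rankone}
For each of the following sources and targets, the comodule maps form a free $R$-module of rank one, compatibly with base change:
\begin{align*}
a&:\widetilde V(\mu)\to\widetilde M\otimes\widetilde M,& a_1&:\widetilde V(\nu)\to\widetilde V(\mu)\otimes\widetilde M,& a_2&:\widetilde V(\nu)\to\widetilde M\otimes\widetilde V(\mu),\\
b&:\widetilde M\otimes\widetilde M\to\widetilde\nabla(\mu),& b_1&:\widetilde\nabla(\mu)\otimes\widetilde M\to\widetilde\nabla(\nu),& b_2&:\widetilde M\otimes\widetilde\nabla(\mu)\to\widetilde\nabla(\nu).
\end{align*}
The same is true for the maps $\widetilde V(\nu)\to\widetilde\nabla(\nu)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lift}, it suffices to check over $k$ that $\Hom$ has dimension one and that $\Ext^1$ vanishes. The last assertion is then (R1). For the others, (R1) shows that $\Ext^1_G(V(\eta),L(\xi))$ is a quotient of $\Hom_G(V(\eta),\nabla(\xi)/L(\xi))$. So it vanishes unless $\eta$ is a weight of $\nabla(\xi)/L(\xi)$, which forces $\xi>\eta$. By duality the same holds for $\Ext^1_G(L(\xi),\nabla(\eta))$.

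This settles $a_1,a_2,b_1,b_2$, since $\nu$ is the highest weight of the tensor products involved, with multiplicity one. The only weight of $M\otimes M$ above $\mu$ is $2\lambda$. The weight $\mu$ has multiplicity one in $\nabla(2\lambda)$, and it occurs in $L(2\lambda)$ because $p\nmid\langle2\lambda,\alpha^\vee\rangle=4$. So $\Ext^1$ vanishes for $a$ and $b$ too. Finally, the $\mu$-weight space of $M\otimes M$ has dimension two, and the root operators between it and the highest weight line are non-zero. Both $\Hom$ spaces therefore have dimension one.
\end{proof}

Choose generators, named as in the lemma. Identifying the two bracketings of $\widetilde M^{\otimes3}$ by the associativity constraint, we get maps
\begin{align*}
S_1&=(a\otimes\id)a_1,& S_2&=(\id\otimes a)a_2&&:\ \widetilde V(\nu)\to\widetilde M^{\otimes3},\\
T_1&=b_1(b\otimes\id),& T_2&=b_2(\id\otimes b)&&:\ \widetilde M^{\otimes3}\to\widetilde\nabla(\nu).
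\end{align*}
The four composites $T_jS_l$ lie in a free module of rank one. We define
$$\kappa_i(\A)=\frac{(T_1S_2)(T_2S_1)}{(T_1S_1)(T_2S_2)}\in R.$$
The computation in Lemma \ref{sixj} below, at $q_i=1$, shows that $T_1S_1$ and $T_2S_2$ are generators and that $\kappa_i\equiv1/4\pmod\m$. Rescaling any generator leaves $\kappa_i$ unchanged. So $\kappa_i$ is independent of the choices, gauge invariant, and compatible with base change.

\begin{definition}
The \emph{parameter} of $\A$ is the element $t(\A)=(t_1,\dots,t_s)\in\m^s$ defined by
$$(2+4t_i+t_i^2)^2=\kappa_i(\A)^{-1}.$$
\end{definition}

The left side is $4+16t_i+\cdots$ and $p$ is odd, so there is a unique solution $t_i\in\m$. All the comodules used have degree $0\in\Gamma$, whence
\begin{equation}\label{twistinv}
t(\A^\omega)=t(\A)\quad\text{for every $3$-cocycle }\omega.
\end{equation}

\begin{lemma}\label{dt}
There is a linear map $dt:H^3_{\rm GS}(A)\to k^s$ such that $t(\A+c)=t(\A)+(dt\otimes\id)[c]$ for any deformation $\A$, any small ideal $I$ and any cocycle $c\in C^3\otimes I$.
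\end{lemma}

\begin{proof}
Over the square zero extension $k\oplus I\epsilon$, the parameter is a map $H^3_{\rm GS}(A)\otimes I\to I^s$. It is natural in the vector space $I$, so it has the form $dt\otimes\id$ with $dt$ linear.

Now consider the deformation $\A+\epsilon c$ over the square zero extension $R\oplus I\epsilon$. Reducing to $R$ and to $k\oplus I\epsilon$ shows that its parameter is $t(\A)+\epsilon(dt\otimes\id)[c]$. Apply the map $r+x\epsilon\mapsto r+x$, which is a ring homomorphism because $I^2=0$.
\end{proof}

\section{The quantum group and its descent}

In this section we show that every value of the parameter occurs.

\subsection{Lusztig's coordinate algebra}
Suppose first that $G$ is simple and simply connected. Lusztig \cite{lu2} defines a Hopf algebra $\cO_q(G)$, free over $\mathbb Z[q^{\pm1}]$ on the dual of the canonical basis of the modified quantized enveloping algebra $\dot{\mathbf U}$. It specializes to $\cO(G)$ over $k$ at $q=1$. Its comodules are $\dot{\mathbf U}$-modules, and include the integral Weyl modules. We normalize $q$ to be the parameter attached to the short roots.

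We need the following properties of the bar involution $q\mapsto q^{-1}$. It is a ring automorphism of $\dot{\mathbf U}$ fixing the canonical basis, so it fixes the structure constants of the coproduct of $\cO_q(G)$. It transforms the product into its twist by the quasi-$R$-matrix $\Theta$, which is an invertible $2$-cocycle defined over $\mathbb Z[q^{\pm1}]$ \cite[4.1.2, 4.1.3, 4.2.4, 24.1.6]{lu1}. Moreover $\Theta=1$ at $q=1$. Indeed, in characteristic zero it is then an endomorphism of each tensor product of two simple modules, and it fixes the generating vector (lowest)$\,\otimes\,$(highest).

For general $G$, choose a central isogeny $T_0\times\widetilde G_1\times\cdots\times\widetilde G_s\to G$, with $T_0$ a torus and $\widetilde G_i$ simply connected. The Hopf algebra $\cO(T_0)\otimes\bigotimes_i\cO_{q_i}(\widetilde G_i)$ is graded by the characters of the center of the source. We define $\cO_q(G)$, where $q=(q_1,\dots,q_s)$, as the sum of its components with degree in $\Gamma$. It is a deformation over
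$$\Omega'=W[[q_1-1,\dots,q_s-1]].$$

\begin{lemma}\label{sixj}
The parameter of $\cO_q(G)$ is given by $t_i=q_i+q_i^{-1}-2$.
\end{lemma}

\begin{proof}
Write $v=q_i$, and let $E,F,K$ be the generators attached to $\alpha$, with
$$\Delta E=E\otimes1+K\otimes E,\qquad\Delta F=1\otimes F+F\otimes K^{-1}.$$
Let $x$ be a highest weight vector of the Weyl module $\widetilde M$, and put $y=Fx$. Then $Kx=v^2x$ and $Ey=(v+v^{-1})x$. We omit tensor signs.

The map $a$ sends a highest weight vector to a generator of the kernel of $E$ in weight $\mu$, which we take to be $xy-v^2yx$. In weight $\mu$, the map $b$ is a linear form killing $F(xx)=xy+v^{-2}yx$, so we may take $b(xy)=1$ and $b(yx)=-v^2$. Up to units, $S_1$ and $S_2$ then send a highest weight vector to
$$xyx-v^2yxx\quad\text{and}\quad xxy-v^2xyx,$$
while in weight $\nu$ we have $T_1=b\otimes x^*$ and $T_2=x^*\otimes b$. Thus $T_1S_1=T_2S_2=1+v^4$ and $T_1S_2=T_2S_1=-v^2$, so $\kappa_i^{-1}=(v^2+v^{-2})^2$. It remains to note that $v^2+v^{-2}=2+4t+t^2$ for $t=v+v^{-1}-2$.
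\end{proof}

\subsection{Descent}
The group $\Sigma=\{\pm1\}^s$ acts on $\Omega'$ by inverting the $q_i$. Since $p$ is odd, the $q_i-q_i^{-1}$ are formal coordinates, and the ring of invariants is
$$\Omega=W[[t_1,\dots,t_s]],\qquad t_i=q_i+q_i^{-1}-2.$$
The extension $\Omega\subset\Omega'$ is ramified, so Galois descent does not apply. We use instead the averaging argument of Glauberman's lemma on coprime actions \cite{gl}.

\begin{proposition}\label{descent}
There is a deformation $\mathcal U$ over $\Omega$ which becomes gauge equivalent to $\cO_q(G)$ over $\Omega'$. Its parameter is $(t_1,\dots,t_s)$.
\end{proposition}

\begin{proof}
The group $\Sigma$ acts on deformations and gauge transformations over $\Omega'$, through their coefficients. Let $\n$ be the maximal ideal of $\Omega'$. Write $\A\sim_n\A'$ if there is a gauge transformation $\A\to\A'$ congruent to the identity modulo $\n^n$. Such a transformation has a leading term in $V_n=C^2\otimes\n^n/\n^{n+1}$, and leading terms add under composition. Every element of $V_n$ occurs as a leading term, for any prescribed source.

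Put $\A_1=\cO_q(G)$. By the properties of $\Theta$, we have $\sigma\A_1\sim_1\A_1$ for all $\sigma\in\Sigma$. Suppose that $\sigma\A_n\sim_n\A_n$ for all $\sigma$. Let $Y$ be the set of $\sim_{n+1}$-classes contained in the $\sim_n$-class of $\A_n$. Then $V_n$ acts transitively on $Y$, and $\Sigma$ acts compatibly on $V_n$ and $Y$. So $Y$ is an affine space over $\mathbb F_p$ with an affine action of the $2$-group $\Sigma$, and the barycenter of an orbit is a fixed point. It is represented by some $\A_{n+1}\sim_n\A_n$ with $\sigma\A_{n+1}\sim_{n+1}\A_{n+1}$ for all $\sigma$.

The $\A_n$ and the composite gauge transformations $\A_1\to\A_n$ converge. The limit deformation $\mathcal U$ is fixed by $\Sigma$, so its coefficients lie in $\Omega$. The $\n$-adic topology induces the adic topology on $\Omega$, so $\mathcal U$ is a deformation over $\Omega$. Its parameter is given by Lemma \ref{sixj}.
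\end{proof}

For $t\in\m^s$, we denote by $\mathcal U_t$ the base change of $\mathcal U$ along the corresponding map $\Omega\to R$. We can now complete the computation of Section 3.

\begin{corollary}\label{exact}
The sequence
$$0\to H^3(\Gamma,k)\overset{\pi^*}\longrightarrow H^3_{\rm GS}(A)\overset{dt}\longrightarrow k^s\to0$$
is exact, and $\pi^*:H^4(\Gamma,k)\to H^4_{\rm GS}(A)$ is injective.
\end{corollary}

\begin{proof}
We have $dt\circ\pi^*=0$ by \eqref{twistinv}, and the deformations $\mathcal U_t$ over $k[\epsilon]/\epsilon^2$ show that $dt$ is onto. By Theorem \ref{cohom}, the cokernel of $\pi^*$ in degree $3$ embeds in a space $E$ of dimension at most $s$. So this cokernel maps isomorphically onto both $k^s$ and $E$. In particular the map $E\to H^4(\Gamma,k)$ is zero.
\end{proof}

\section{Classification of deformations}

We are now in a position to answer Question \ref{ques}.

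\begin{theorem}\label{main}
Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p$ satisfying \eqref{star}. For any artinian local $W$-algebra $(R,\m)$ with residue field $k$, the map
$$\m^s\times H^3(\Gamma,1+\m)\longrightarrow\Def_G(R),\qquad(t,[\omega])\longmapsto[\mathcal U_t^\omega]$$
is bijective.
\end{theorem}

\begin{proof}
The deformation $\mathcal U_t^\omega$ has parameter $t$, so it is enough to prove the following two claims.
\begin{enumerate}
\item[(a)] If $t(\A)=t(\A')$, then $\A'$ is gauge equivalent to $\A^\omega$ for some cocycle $\omega$.
\item[(b)] Any gauge transformation $\xi:\A\to\A^\omega$ has the form $\beta\circ\iota(u)$, where $\beta$ is a $2$-cochain on $\Gamma$ with values in $1+\m$. In particular $\omega=d\beta$.
\end{enumerate}
Note that $\A^\omega$ determines $\omega$, because $\varepsilon$ is non-zero on each $A_\gamma$. Both claims are clear for $R=k$. We argue by induction on the length of $R$, and fix a non-zero small ideal $I$.

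(a) Apply the induction hypothesis, and lift the resulting gauge transformation and cocycle to $R$. We may then assume that $\A'=\A^\omega+c$, where $c\in C^3\otimes I$ and $\omega$ is a cochain with $d\omega=1+o$ for some $o\in Z^4(\Gamma,I)$. Since $\A'$ is a deformation, Lemma \ref{lin}(1) shows that $\pi^*o$ is a coboundary. By Corollary \ref{exact}, $o$ is a coboundary. After multiplying $\omega$ by a cochain with values in $1+I$, and changing $c$ accordingly, we may assume that $\omega$ is a cocycle. Then $c$ is a cocycle too.

By Lemma \ref{dt} and \eqref{twistinv}, we have $(dt\otimes\id)[c]=t(\A')-t(\A)=0$. Corollary \ref{exact} gives $c=\pi^*w+Db$ with $w\in Z^3(\Gamma,I)$. By Lemma \ref{lin}(2), $\A'$ is gauge equivalent to $\A^{\omega(1+w)}$.

(b) Apply the induction hypothesis, lift the resulting $\beta$ and $u$ to $R$, and replace $\xi$ by $\beta^{-1}\circ\xi\circ\iota(u)^{-1}$. We may then assume that $\xi=1+b$ with $b\in C^2\otimes I$. It follows that $\omega=1+w$, with $w\in Z^3(\Gamma,I)$ and $Db=\pi^*w$. As $\pi^*$ is injective on $H^3$, we have $w=d\beta'$ for some $2$-cochain $\beta'$ with values in $I$. As $\pi^*$ is surjective on $H^2$, the cocycle $b-\pi^*\beta'$ equals $\pi^*\beta''+Dv$, with $\beta''\in Z^2(\Gamma,I)$ and $v\in C^1\otimes I$. By Lemma \ref{lin}(3), $\xi=(1+\beta'+\beta'')\circ\iota(\varepsilon+v)$.
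\end{proof}

\begin{corollary}
Let $\A$ be a deformation over $R$ with parameter $t$. Over the finite free extension
$$R'=R[q_1,\dots,q_s]/\big(q_i^2-(2+t_i)q_i+1\big),$$
it is gauge equivalent to $\cO_q(G)^\omega$ for some $\omega\in Z^3(\Gamma,1+\m)$. If $H^3(\Gamma,k)=0$, for instance if $G={\rm GL}_n$ or if $G$ is adjoint, then every bialgebra deformation of $\cO(G)$ becomes isomorphic over $R'$ to a $2$-cocycle twist of $\cO_q(G)$.
\end{corollary}

\begin{proof}
The ring $R'$ is local, with $q_i\equiv1$ modulo its maximal ideal. The first assertion thus follows from Theorem \ref{main} and Proposition \ref{descent}. If $H^3(\Gamma,k)=0$, then filtering by the powers of $\m$ gives $H^3(\Gamma,1+\m)=0$. Finally, a twist between two structures with trivial associator is a $2$-cocycle.
\end{proof}

For simple groups we obtain a universal deformation. The statement covers in particular all lifts of $\Rep(G)$ over complete discrete valuation rings with residue field $k$.

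\begin{corollary}
Assume that $G$ is simple, and let $m$ be the $p$-part of $|\Gamma|$. For any complete noetherian local $W$-algebra $R$ with residue field $k$, the gauge classes of deformations over $R$ are in natural bijection with the local $W$-algebra maps
$$W[[t]][\tau]/(\tau^m-1)\longrightarrow R.$$
\end{corollary}

\begin{proof}
Suppose first that $R$ is artinian. The group $U=1+\m$ is killed by a power of $p$, and the $p$-part of $\Gamma$ is cyclic, since $p$ is odd. Hence $H^3(\Gamma,U)=\{\tau\in U:\tau^m=1\}$, and Theorem \ref{main} applies. The class of $\tau$ is inflated from the cocycle $(x,y,z)\mapsto\tau^{x\lfloor(y+z)/m\rfloor}$ on $\mathbb Z/m$, where $0\leq x,y,z<m$. This formula also produces a deformation for each $(t,\tau)$ over a complete ring.

We have $H^2(\Gamma,U)=U/U^m$, so $2$-cocycles lift along surjections of artinian rings. By claim (b) above, so do all gauge automorphisms. Therefore, if two deformations over a complete ring are equivalent over each artinian quotient, the equivalences can be chosen compatibly.
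\end{proof}

\section{The excluded characteristics}

For a simple adjoint group satisfying \eqref{star}, Corollary \ref{exact} says that the space $H^3_{\rm GS}(A)$ of first order deformations has dimension one. We conclude by showing that both parts of \eqref{star} are needed.

\begin{proposition}
If $G={\rm PGL}_2$ and $p=2$, or if $G$ has type $G_2$ and $p=3$, then $\dim H^3_{\rm GS}(\cO(G))\geq2$.
\end{proposition}

\begin{proof}
We use the spectral sequence $E_2^{a,b}=H^a(G,\Lambda^b\g)$ of Proposition \ref{ss}. We have $E_2^{0,3}\neq0$, by reducing a primitive invariant vector from characteristic zero. It suffices to prove that
$$H^*(G,\g)=0,\qquad H^1(G,\Lambda^2\g)\neq0,\qquad d_2:E_2^{0,3}\to E_2^{2,2}\ \text{ is zero},$$
since then $E_2^{0,3}$ and $E_2^{1,2}$ both survive.

For ${\rm PGL}_2$, the proof of Lemma \ref{adj} still gives $\g=\nabla(\alpha)$, so $H^*(G,\g)=0$ and $\Lambda^2\g\simeq\g^*=V(\alpha)$. The exact sequences
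$$0\to L(\alpha)\to\nabla(\alpha)\to k\to0,\qquad0\to k\to V(\alpha)\to L(\alpha)\to0$$
give $H^1(G,\Lambda^2\g)=k$ and $H^2(G,\Lambda^2\g)=0$, as required.

For $G_2$, let $V$ be the $7$-dimensional Weyl module, which is simple and orthogonal in characteristic $3$. Put $N=\Lambda^2V\simeq\mathfrak{so}(V)$. The quotient $N/\g$ has the character of $V$, so we have exact sequences
$$0\to\g\to N\to V\to0,\qquad0\to\Lambda^2\g\to\Lambda^2N\to N\otimes V\to S^2V\to0.$$
By (R2), all terms other than $\g$ and $\Lambda^2\g$ have good filtrations. In characteristic zero, $N$ is the sum of two non-isomorphic simple orthogonal modules, one of which is $V$. Thus $N$, $V$ and $\Lambda^2N$ have no invariants, while $N\otimes V$ and $S^2V$ each have a line of invariants. It follows that $H^*(G,\g)=0$, and that $H^1(G,\Lambda^2\g)$ is the kernel of
$$\Hom_G(V,N)=(N\otimes V)^G\longrightarrow(S^2V)^G.$$
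If this map were non-zero, then $N\to V$ would split. Both $\g$ and $\g^*$ would have good filtrations, so $\g\simeq\nabla(\theta)\simeq V(\theta)$ would be simple. But in characteristic $3$ the short root vectors generate a proper submodule. Hence $H^1(G,\Lambda^2\g)=k$.

Finally, inversion in $G$ commutes with conjugation and fixes the identity element. So it acts on the spectral sequence, by $(-1)^b$ on $E_2^{a,b}$. As $p$ is odd, this forces $d_2=0$.
\end{proof}

\end{document}
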